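\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}[1]{\overline{#1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{exa}[prop]{Example}

\begin{document}

\title{Immersed homology classes in manifolds without torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a closed oriented manifold with torsion-free homology can have homology classes
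which are not represented by immersions. This answers a question of D.~Crowley and M.~Grant
\cite{CG}. We also measure the failure exactly: the least positive integer which multiplies
every class of codimension $k$, in every such manifold, into an immersed one is
$\lfloor (k-1)/2\rfloor!$. In particular, counterexamples exist precisely for $k\geq 5$.
The lower bound comes from the study of unstable operations from complex cobordism to
$p$-adic measures.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{Intro}

An integral homology class of a closed oriented manifold $M$ is {\it Steenrod representable}
if it has the form $f_*[L]$ for a map $f:L\to M$ from a closed oriented manifold.
It is {\it immersed}, respectively {\it embedded}, if $f$ can be chosen to be an immersion,
respectively an embedding. R.~Thom \cite{Th} found classes which are not Steenrod representable.
All obstructions to Steenrod representability are torsion, so they disappear when $H_*(M)$ is
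torsion-free. Obstructions to embedding do not: C.~Bohr, B.~Hanke and D.~Kotschick \cite{BHK}
showed that the generator of $H_7(Sp(2))$ is not embedded.

Less is known about immersions. M.~Grant and A.~Sz\H{u}cs \cite{GS} gave the first examples of
mod $2$ classes which are not immersed. D.~Crowley and M.~Grant \cite{CG} proved that the above
class in $Sp(2)$ is immersed, and found Steenrod representable classes of order $2$ which are not.
The obstructions used in these two papers are integral Bocksteins, so they too vanish in the
absence of torsion. Two questions were left open in \cite[Sect.~1]{CG}:
is every Steenrod representable class of infinite order immersed, and is every class in a
manifold with torsion-free homology immersed?

We answer both questions in the negative, and determine the size of the obstruction.
Put $j=\lfloor (k-1)/2\rfloor$. If $H_*(M)$ is torsion-free, then $j!$ times any class of
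codimension $k$ is immersed, whatever the dimension of $M$ (Proposition \ref{upper}).
Our main result, Theorem \ref{main}, says that this is optimal: there is such a manifold with
$$
H^k(M)=\zz\hspace{1cm}\text{and}\hspace{1cm}\{\text{duals of immersed classes}\}=j!\cdot\zz.
$$
Consequently, the second question has a positive answer for $k\leq 4$ and a negative answer for
every $k\geq 5$ (Corollary \ref{answer}). We finish with the examples in codimensions $5$ and $6$
and with a conjecture about singular maps.

The main result is deduced from a $p$-adic statement, Theorem \ref{padic}, about the spaces
representing complex cobordism. These spaces have no torsion by a theorem of W.~S.~Wilson
\cite{Wi}. If a multiple of the fundamental class of such a space is immersed, then the Segal
conjecture, in the form of \cite{MSZ}, turns this into an {\it additive unstable operation} from
complex cobordism to $p$-adic measures on a space of matrices. Additivity forces the measures to
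be concentrated on matrices of rank at most one, and the permanent of such a $j\times j$ matrix is
divisible by $j!$. The idea of studying unstable operations through their values on products of
projective spaces is taken from T.~Kashiwabara \cite{Kas} and A.~Vishik \cite{Vi}.

All manifolds below are smooth, closed and oriented, and the source of an immersion need not be
connected. Cohomology is integral unless other coefficients are shown. The letter $j$ always stands
for $\lfloor (k-1)/2\rfloor$, so that $k=2j+1$ or $k=2j+2$.

\section{Immersed classes}
\label{Imm}

Write $\{X,Z\}$ for the group of stable homotopy classes of pointed maps, $\sigma$ for the
suspension isomorphism, and $U\in\widetilde{H}^k(MSO(k))$ for the Thom class.
By the theorem of R.~Wells (\cite{We}, see also \cite[1.1]{CG}), the Poincar\'e dual of
$x\in H^k(M)$ is immersed if and only if
$$
x=g^*U\hspace{5mm}\text{for some}\hspace{5mm}g\in\{M_+,MSO(k)\}.
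$$
This condition makes sense with any finite complex in place of $M$, and we call $x$ itself
{\it immersed} when it holds. Immersed classes form a subgroup and are preserved by pull-backs
along stable maps. They include the Euler classes of oriented bundles of rank $k$.

We will use the transfer of J.~C.~Becker and D.~H.~Gottlieb \cite{BG}. For a bundle $\pi:G\to X$
with compact Lie structure group whose fibres are oriented closed manifolds, this is a stable map
$t:X_+\to G_+$ with $t^*(y)=\pi_!(y\cdot e(T_{\pi}))$. In particular, $t^*\pi^*$ is the
multiplication by the Euler characteristic of the fibre. The transfer is also defined for pairs,
and so for Thom spaces.

\begin{prop}
\label{upper}
Let $X$ be a finite complex with torsion-free homology, and $x\in H^k(X)$, $k\geq 1$.
Then $j!\cdot x$ is immersed.
\end{prop}

\begin{proof}
The Atiyah--Hirzebruch spectral sequence of $X$ degenerates \cite{AH}. So there is
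$\xi\in K^k(X)$ whose Chern character is $x$ plus terms of higher degree.

Let $k=2j+2$. Write $\xi=[E]-n$ for a complex bundle $E$ of rank $n>j$. By Newton's formulas,
$c_{j+1}(E)=\pm j!\cdot x$. Let $\pi:G\to X$ be the bundle of $(j+1)$-planes in $E$, and $E'$ be the
tautological bundle on $G$. By the splitting principle and the localization formula,
$$
t^*(c_{j+1}(E'))=\pi_!\big(c_{j+1}(E')\cdot e(T_{\pi})\big)
$$
is the sum of the products of Chern roots of $E$ over all $(j+1)$-element subsets, that is,
$c_{j+1}(E)$. Since $c_{j+1}(E')$ is an Euler class, $c_{j+1}(E)$ is immersed.

Let $k=2j+1$. Represent $\xi$ by a map $\varphi:X\to U(n)$ with $n>j$. The ring $H^*(U(n))$ is
exterior on the classes $u_{2i+1}$ obtained by looping $c_{i+1}$, and the Chern character of the
universal element of $K^1(U(n))$ is $\sum_i\pm u_{2i+1}/i!$. Hence $\varphi^*u_{2i+1}=0$ for $i<j$,
and $\varphi^*u_k=\pm j!\cdot x$. The reflection map $\Sigma\cp^{n-1}_+\to U(n)$ pulls $u_k$ back to
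$\pm\sigma c_1(H)^j$, where $H$ is the Hopf bundle, and this map has a stable retraction
\cite{Mi}. The class $\sigma c_1(H)^j$ is the pull-back of $U$ along
$$
\Sigma\cp^{n-1}_+\to\Sigma\op{Th}(H^{\oplus j})=\op{Th}(H^{\oplus j}\oplus\rr)\to MSO(k).
$$
Pulling it back along the retraction, we get an immersed class on $U(n)$ which equals $\pm u_k$
modulo decomposable elements. Its image under $\varphi^*$ is $\pm j!\cdot x$.
\end{proof}

From now on $k\geq 3$. Let $Y=\Omega^{\infty}\Sigma^kMU$ be the space representing the $k$-th
complex cobordism group. It is $(k-1)$-connected and has finite type. The group $H^k(Y)\cong\zz$ is
generated by the class $\iota$ which represents the Thom homomorphism $MU^k\to H^k$.
Wilson's theorem (\cite{Wi}, see also \cite{RW}) states that
\begin{equation}
\label{Wilson}
H_*(Y)\ \text{is torsion-free}.
\end{equation}
We fix a cell structure on $Y$ with finite skeleta $Y^{(n)}$. These have torsion-free homology as
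well, since the top homology group of a finite complex is free. They can be replaced by manifolds in
the usual way.

\begin{prop}
\label{thick}
For $n>k$ there are a $(k-1)$-connected stably parallelizable manifold $M$ with torsion-free
homology and a map $Y^{(n)}\to M$ inducing an isomorphism on $H^k$.
\end{prop}

\begin{proof}
Embed an $n$-dimensional polyhedron homotopy equivalent to $Y^{(n)}$ into $\rr^{2n+3}$. Let $V$ be a
smooth regular neighbourhood of it, and $M=\partial V$. Then $M$ is stably parallelizable. By general
position the pair $(V,M)$ is $(n+2)$-connected. So $M$ is $(k-1)$-connected, and the equivalence
$Y^{(n)}\to V$ deforms into $M$. For $i\leq n$ we have $H_i(M)=H_i(V)$, while for $i>n$ we have
$H_i(M)=H_{i+1}(V,M)=H^{2n+2-i}(V)$. All these groups are torsion-free.
\end{proof}

\section{Stable maps and $p$-adic measures}
\label{Meas}

Fix a prime $p$. For pointed complexes $X$ and $Z$ with finite skeleta, put
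$$
\{X,Z\}^{\wedge}=\varprojlim_n\,\{X^{(n)},Z\}\otimes\zz_p.
$$
Elements of these groups can be composed. They act on $H^*(-;\zz_p)$ and on the completed
$K$-theory $\varprojlim_n K^*(X^{(n)})\otimes\zz_p$, compatibly with the Chern character.

Let $r=\lfloor k/2\rfloor$, and $\TT=(S^1)^r$ be the standard maximal torus of $SO(k)$, so that
$H^*(B\TT)=\zz[y_1,\ldots,y_r]$. Let $T$ be any torus and $\Lambda$ be its character group, so that
$H^*(BT)=\op{Sym}^*\Lambda$. Put
$$
\Lambda_p=\Lambda\otimes\zz_p,\hspace{1cm}S=\op{Hom}(T,\TT)\otimes\zz_p=\Lambda_p^r.
$$
A point of $S$ is written as $\rho=(\rho_1,\ldots,\rho_r)$. A {\it measure} on $S$ is an element of
$\varprojlim_n\zz_p[S/p^nS]$ or, equivalently, a $\zz_p$-linear functional on the continuous
functions $S\to\zz_p$. A homomorphism of tori $T'\to T$ gives a map $S\to S'$, along which measures
are pushed forward. The word {\it natural} will refer to these homomorphisms.

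For a subgroup $C$ of a finite group $A$ and a homomorphism $\rho:C\to\TT$, let $[C,\rho]$ be the
composition of the transfer $BA_+\to BC_+$ with $B\rho$. The following is a special case of the
Segal conjecture with compact Lie target, proved by J.~P.~May, V.~P.~Snaith and P.~Zelewski
\cite{MSZ} on the basis of G.~Carlsson's theorem \cite{Ca}.

\begin{thm}[\cite{MSZ}]
\label{Segal}
For a finite abelian $p$-group $A$, the elements $[C,\rho]$ form a $\zz_p$-basis of
$\{BA_+,B\TT_+\}^{\wedge}$.
\end{thm}

When $A$ is replaced by a torus, the transfers disappear (compare \cite{Fe}).

\begin{prop}
\label{measure}
One can attach to each $g\in\{BT_+,B\TT_+\}^{\wedge}$ a measure $\mu_g$ on $S$, additively in $g$ and
naturally in $T$, so that for any polynomial $P\in H^*(B\TT)$,
$$
g^*P=\int_SP(\rho_1,\ldots,\rho_r)\,d\mu_g(\rho)\ \in\ \op{Sym}^*\Lambda_p.
$$
\end{prop}

\begin{proof}
Let $A_n\subset T$ be the subgroup of elements killed by $p^n$. Expand the restriction $g_n$ of $g$
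to $BA_n$ in the basis of Theorem \ref{Segal}. By the double coset formula, the restriction from
$A_{n+s}$ to $A_n$ is given by
$$
[C,\rho]\mapsto|A_{n+s}:A_nC|\cdot[A_n\cap C,\ \rho|_{A_n\cap C}].
$$
Since $A_n=p^sA_{n+s}$, the condition $A_n\not\subset C$ means that $p^s$ does not kill
$A_{n+s}/C$. In this case the group $A_{n+s}/A_nC=(A_{n+s}/C)/p^s$ has order divisible by $p^s$.
Thus the coefficients of $g_n$ at proper subgroups of $A_n$ are divisible by $p^s$ for all $s$, and
so vanish.

We conclude that $g_n$ is a unique linear combination of the maps $B\rho$, where $\rho$ runs
through $\op{Hom}(A_n,\TT)=S/p^nS$. These combinations are compatible as $n$ varies, and we let
$\mu_g$ be the measure they define. Additivity and naturality follow from uniqueness.
For constant $P$ the formula is clear. For $P$ homogeneous of degree $d>0$, the two sides have the
same restriction to each $BA_n$, and $\op{Sym}^d\Lambda/p^n$ embeds into $H^{2d}(BA_n)$ by the
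K\"unneth formula.
\end{proof}

Now we pass from $B\TT$ to $MSO(k)$. Put $\eps=k-2r\in\{0,1\}$. The Weyl group $W$ of $SO(k)$ acts
on the $y_i$ and on the $\rho_i$ by signed permutations. Let $\op{sg}(w)$ be the product of the
signs in $w\in W$. For even $k$ it is always $1$. Recall that
$H^*(BSO(k);\qq)=\qq[y_1,\ldots,y_r]^W$.

The restriction of the universal bundle to $B\TT$ has the Thom space
$\Sigma^{\eps}(\cp^{\infty})^{\wedge r}$, and the projection onto this space from
$\Sigma^{\eps}B\TT_+$ has a stable section. Composing the transfer of $B\TT\to BSO(k)$ on Thom spaces
with this section, we get $\tau\in\{MSO(k),\Sigma^{\eps}B\TT_+\}^{\wedge}$.
Since $\chi(SO(k)/\TT)=|W|$, for any $W$-invariant polynomial $P$ we have
$$
\tau^*\big(\sigma^{\eps}(y_1\cdots y_r\cdot P)\big)=|W|\cdot U\cdot P.
$$
For $g\in\{\Sigma^{\eps}BT_+,MSO(k)\}^{\wedge}$ we write $\mu_g$ for the measure attached to
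$\Sigma^{-\eps}(\tau\circ g)$, and put
$$
I_g(h)=\frac{1}{|W|}\int_Sh\,d\mu_g.
$$
Then Proposition \ref{measure} gives
\begin{equation}
\label{formula}
g^*(U\cdot P)=\sigma^{\eps}I_g\big(\rho_1\cdots\rho_r\cdot P(\rho)\big),
\end{equation}
where $I_g$ is applied coefficientwise. It will be essential that the denominator $|W|$ cancels.

\begin{prop}
\label{integral}
Let $\mathcal{C}$ be the module of continuous functions $h:S\to\zz_p$ such that
$h(w\rho)=\op{sg}(w)h(\rho)$ for all $w\in W$, and $h(\rho)=0$ whenever some $\rho_i$ is zero.
Then $I_g(\mathcal{C})\subset\zz_p$.
\end{prop}

\begin{proof}
First we use $K$-theory to produce many functions with integral $I_g$.
Choose a basis $a_1,\ldots,a_m$ of $\Lambda$ and put $X_s=e^{a_s}-1$. The Chern character identifies
the completed $K$-theory of $BT$ with $R=\zz_p[[X_1,\ldots,X_m]]$.
For $\ell=\sum\ell_sa_s\in\Lambda_p$, the series $e^{\ell}=\prod(1+X_s)^{\ell_s}$ belongs to $R$, and
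its coefficients are continuous functions of $\ell$.

For a spin bundle of rank $k$, the Thom class of \cite{ABS} has Chern character
$\pm U\cdot\prod_i(e^{y_i/2}-e^{-y_i/2})/y_i$, and the full complex spinor bundle has Chern character
$\prod_i(e^{y_i/2}+e^{-y_i/2})$. Both are built from spinors, on which the kernel of
$Spin(k)\to SO(k)$ acts by the sign. So their product, the symbol of the signature operator, is
defined for all oriented bundles. It is a class in $K^k$ of $MSO(k)$ with Chern character
$\pm U\cdot\prod_i(e^{y_i}-e^{-y_i})/y_i$. We may multiply it by any virtual representation
$\chi\in R(SO(k))=\zz[e^{\pm y_1},\ldots,e^{\pm y_r}]^W$. Pulling back along $g$ and applying
(\ref{formula}), we obtain
\begin{equation}
\label{Kint}
I_g\big(\Delta(\rho)\cdot\chi(\rho)\big)\in R,\hspace{5mm}\text{where}\hspace{5mm}
\Delta(\rho)=\prod_{i=1}^r(e^{\rho_i}-e^{-\rho_i}).
\end{equation}
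All coefficients of $\Delta\cdot\chi$, as a series in the $X_s$, belong to $\mathcal{C}$.

Let $c\geq 0$ be the least integer with $p^cI_g(\mathcal{C})\subset\zz_p$, and suppose that $c>0$.
Then $p^cI_g$ reduces to a non-zero functional $\mathcal{C}/p\to\ff_p$. The space $\mathcal{C}/p$
embeds into the space of locally constant functions $S\to\ff_p$, and we extend our functional to
the latter. This gives an $\ff_p$-valued measure $\lambda$ on $S$.
Let $F$ be the completion of the fraction field of $R/p$ with respect to the order of vanishing at
the origin. Integration against $\lambda$ is a continuous $F$-linear functional on the continuous
functions $S\to F$. Denoting reduction modulo $p$ by a bar, we get from (\ref{Kint}) and $c>0$ that
\begin{equation}
\label{zero}
\int_S\ov{\Delta}\cdot\ov{\chi}\,d\lambda=0\hspace{5mm}\text{for all}\ \chi\in R(SO(k)).
\end{equation}

The homomorphism $\ell\mapsto\ov{e^{\ell}}$ from $\Lambda_p$ to $F^{\times}$ is injective. This has
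two consequences. First, $\ov{\Delta}(\rho)\neq 0$ when all $\rho_i$ are non-zero. Second, the
functions $\ov{\chi}$ separate the points of $S/W$. Indeed, two homomorphisms from
$\zz[e^{\pm y_1},\ldots,e^{\pm y_r}]$ to a field which agree on the invariants of the finite group $W$
are $W$-conjugate \cite[Ch.~V, \S2, no.~2]{Bou}.
By I.~Kaplansky's version of the Stone--Weierstrass theorem \cite{Kap}, an $F$-algebra of continuous
functions on a profinite space which contains the constants and separates points is uniformly dense.
This applies to the $F$-span of the $\ov{\chi}$ on $S/W$.

Now take $h\in\mathcal{C}$. The set where $\ov{h}\neq 0$ is open and closed, and $\ov{\Delta}$ has no
zeros on it. So $\ov{h}/\ov{\Delta}$, extended by zero, is a continuous $W$-invariant function.
Hence $\ov{h}$ is a uniform limit of $F$-linear combinations of the functions
$\ov{\Delta}\cdot\ov{\chi}$, and $\int\ov{h}\,d\lambda=0$ by (\ref{zero}). Thus our functional on
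$\mathcal{C}/p$ is zero, a contradiction. So $c=0$.
\end{proof}

\section{Additive operations on complex cobordism}
\label{Oper}

For a character $\ell\in\Lambda$, let $x(\ell)\in MU^2(BT)$ be the Chern class of the corresponding
line bundle. Then $MU^*(BT)$ is the ring of power series over $MU^*$ in $x(a_1),\ldots,x(a_m)$.
We say that $\rho\in S$ has {\it rank at most one} if $\rho_i=s_i\ell$ for some $\ell\in\Lambda_p$ and
$s_i\in\zz_p$. Equivalently, all $2\times 2$ minors of the matrix of coordinates of $\rho$ vanish.

\begin{prop}
\label{rank}
Suppose that for every torus $T$ we are given a homomorphism $\nu$ from $MU^{2j}(BT)$ to the group
of measures on $S$, and that these homomorphisms are natural. Let $Z\subset S$ be an open and closed
subset containing no points of rank at most one. Then $\int_Zh\,d\nu(z)=0$ for all $z$ and all
continuous $h$.
\end{prop}

\begin{proof}
Fix indices $i_1,\ldots,i_n\in\{1,\ldots,r\}$ and consider the moment
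$$
\theta(z)=\int_S\rho_{i_1}\otimes\cdots\otimes\rho_{i_n}\,d\nu(z)\ \in\ \Lambda^{\otimes n}\otimes\qq_p.
$$
It is additive and natural. Let us show that $\theta(z)$ is a symmetric tensor.

Let $J\subset MU^{2j}(BT)$ be the subgroup of series of order greater than $n$. Any element of $J$ is
a finite sum of pull-backs, along homomorphisms $T\to T\times(S^1)^{n+1}$, of classes
$$
q=z'\cdot x(u_0)\cdots x(u_n),
$$
where $z'\in MU^*(BT)$ and $u_0,\ldots,u_n$ are the standard characters of $(S^1)^{n+1}$.
The class $q$ vanishes on the kernel of each $u_s$. By naturality, every basis tensor occurring in
$\theta(q)$ involves each of $u_0,\ldots,u_n$. As there are only $n$ tensor factors, $\theta(q)=0$.
So $\theta$ factors through $(MU^{2j}(BT)/J)\otimes\qq$.

Let $\log$ be the logarithm of the formal group law of $MU$. The series $\log x(\ell)$ is additive
in $\ell$, and the $\log x(a_s)$ can serve rationally as the variables of our power series.
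Since $\op{Sym}^d\Lambda\otimes\qq$ is spanned by $d$-th powers, the space
$(MU^{2j}(BT)/J)\otimes\qq$ is spanned by elements $b\cdot(\log x(\ell))^d$ with
$b\in MU^*\otimes\qq$. Such an element comes from the circle via $\ell:T\to S^1$. So $\theta$ takes it
to a multiple of $\ell^{\otimes n}$, which is symmetric.

Symmetry in the first two factors, for all choices of $n$ and of the indices, means that
$\int_SD\cdot P\,d\nu(z)=0$ for every $2\times 2$ minor $D$ and every polynomial function $P$ on $S$.
Polynomials are dense, so the same holds for every continuous $P:S\to\qq_p$.
It remains to cut $Z$ into finitely many open and closed pieces, on each of which some minor $D$ has
no zeros, and to take $P=h/D$ on the piece and $P=0$ elsewhere.
\end{proof}

\begin{thm}
\label{padic}
Let $\gamma\in\{Y,MSO(k)\}^{\wedge}$, and let $N\in\zz_p$ be defined by $\gamma^*U=N\cdot\iota$.
Then $N\in j!\cdot\zz_p$.
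\end{thm}

\begin{proof}
A class $q\in MU^{2r}(BT)=\widetilde{MU}{}^k(\Sigma^{\eps}BT_+)$ is the same as a homotopy class of
pointed maps $\Sigma^{\eps}BT_+\to Y$. Composing it with $\gamma$, we get an element
$g\in\{\Sigma^{\eps}BT_+,MSO(k)\}^{\wedge}$. We write $\mu_q$ and $I_q$ for $\mu_g$ and $I_g$.
The measure $\mu_q$ depends on $q$ naturally. Formula (\ref{formula}) with $P=1$ reads
\begin{equation}
\label{Euler}
N\cdot\iota(q)=I_q(\rho_1\cdots\rho_r),
\end{equation}
where $\iota(q)\in H^{2r}(BT)$ is the image of $q$ under the Thom homomorphism.

Let $T_0=(S^1)^j$, with standard characters $a_1,\ldots,a_j$, and put
$$
z_0=x(a_1)\cdots x(a_j)\in MU^{2j}(BT_0).
$$
For $\zz_p$-linear forms $\ell_1,\ldots,\ell_j$ in the $a_s$, let $\op{per}(\ell_1,\ldots,\ell_j)$ be the
coefficient of $a_1\cdots a_j$ in $\ell_1\cdots\ell_j$. This is the permanent of the matrix of
coordinates. By the multinomial formula, for any such form $\ell$ and any $s_i\in\zz_p$,
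\begin{equation}
\label{per}
\op{per}(s_1\ell,\ldots,s_j\ell)\in j!\cdot\zz_p.
\end{equation}

{\it The case $k=2j+1$.} Here $r=j$ and $\eps=1$. Addition in $\widetilde{MU}{}^k(\Sigma BT_+)$ can be
computed using the suspension coordinate, and so it is respected by the passage to stable maps.
Hence $z\mapsto\mu_z$ is additive, and Proposition \ref{rank} applies to it.

Take $T=T_0$ and $h(\rho)=\op{per}(\rho_1,\ldots,\rho_j)$. Then $h\in\mathcal{C}$, and comparing the
coefficients of $a_1\cdots a_j$ in (\ref{Euler}) gives $N=I_{z_0}(h)$.
Let $\Omega\subset S$ be the set where $h$ is divisible by $j!$. It is open, closed and $W$-invariant.
By (\ref{per}) it contains all points of rank at most one. So the complement of $\Omega$ does not
contribute to the integral, and
$$
N=j!\cdot I_{z_0}\Big(\mathbf{1}_{\Omega}\cdot\frac{h}{j!}\Big).
$$
The function in brackets belongs to $\mathcal{C}$. By Proposition \ref{integral}, $N\in j!\cdot\zz_p$.

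{\it The case $k=2j+2$.} Here $r=j+1$ and $\eps=0$. The operation $q\mapsto\mu_q$ need not be
additive, so we linearize it. Let $u$ be the character of $T\times S^1$ given by the second
projection. For $z\in MU^{2j}(BT)$ we have the class $z\cdot x(u)\in MU^k(B(T\times S^1))$. Its
measure lives on the tuples
$$
(\rho_1+v_1u,\ \ldots,\ \rho_r+v_ru),\hspace{1cm}(\rho,v)\in S\times\zz_p^r.
$$
For $1\leq i\leq r$, define a measure $\nu_i(z)$ on $S$ by
$$
\int_Sf(\rho)\,d\nu_i(z)=\int_{S\times\zz_p^r}v_i\cdot f(\rho)\,d\mu_{z\cdot x(u)}.
$$
It is natural in $T$. To see that it is additive, take $z',z''\in MU^{2j}(BT)$ and consider the class
$$
q=z'\cdot x(u')+z''\cdot x(u'')
$$
for the torus $T\times S^1\times S^1$. Its measure $\mu_q$ lives on triples $(\rho,v',v'')$.
The two coordinate embeddings and the diagonal embedding of $S^1$ into $S^1\times S^1$ pull $q$ back to
$z'\cdot x(u)$, $z''\cdot x(u)$ and $(z'+z'')\cdot x(u)$. They push $\mu_q$ forward along the maps
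$v=v'$, $v=v''$ and $v=v'+v''$, respectively. Therefore
$\nu_i(z'+z'')=\nu_i(z')+\nu_i(z'')$, and Proposition \ref{rank} applies to each $\nu_i$.

Take $T=T_0$. The coefficient of $a_1\cdots a_ju$ in $\prod_i(\rho_i+v_iu)$ is
$$
h(\rho,v)=\sum_{i=1}^rv_i\cdot h_i(\rho),\hspace{5mm}\text{where}\hspace{5mm}
h_i(\rho)=\op{per}(\rho_1,\ldots,\widehat{\rho_i},\ldots,\rho_r).
$$
This function belongs to the module $\mathcal{C}$ of the torus $T_0\times S^1$, and (\ref{Euler})
gives $N=I_{z_0\cdot x(u)}(h)$. Let $\Omega\subset S$ be the set where all the $h_i$ are divisible
by $j!$. Again, it is open, closed and $W$-invariant, and contains all points of rank at most one.
The integral of $h$ over $(S\setminus\Omega)\times\zz_p^r$ equals
$$
\sum_{i=1}^r\int_{S\setminus\Omega}h_i\,d\nu_i(z_0)=0.
$$
So $N=j!\cdot I_{z_0\cdot x(u)}(\mathbf{1}_{\Omega\times\zz_p^r}\cdot h/j!)$, and this belongs to
$j!\cdot\zz_p$ by Proposition \ref{integral}.
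\end{proof}

\begin{rem}
The order of $W$ is itself divisible by $j!$. So the transfer to the maximal torus alone would give
no information on $N$, and Proposition \ref{integral} is needed at every prime.
\end{rem}

\begin{thm}
\label{main}
Let $k\geq 3$. There is a $(k-1)$-connected stably parallelizable manifold $M$ with torsion-free
homology and with $H^k(M)=\zz\cdot x\cong\zz$, such that the Poincar\'e dual of $N\cdot x$ is immersed
if and only if $N$ is divisible by $\lfloor (k-1)/2\rfloor!$.
\end{thm}

\begin{proof}
For $n>k$, the integers $N$ for which $N\cdot\iota$ is immersed on $Y^{(n)}$ form a subgroup $d_n\zz$,
with $d_n\geq 0$. Clearly, $d_n$ divides $d_{n+1}$. By (\ref{Wilson}) and Proposition \ref{upper},
$d_n$ divides $j!$. So $d_n$ takes a constant value $d$ for large $n$.

Let $p$ be any prime. The sets
$$
\big\{\,g\in\{Y^{(n)},MSO(k)\}\otimes\zz_p\ \big|\ g^*U=d\cdot\iota\,\big\}
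$$
are compact and non-empty, so their inverse limit is non-empty. Applying Theorem \ref{padic} to an
element of this limit, we get $d\in j!\cdot\zz_p$. As this holds for all $p$, we have $d=j!$.

Choose $n$ with $d_n=j!$, and let $M$ be the manifold of Proposition \ref{thick}, with $x$
corresponding to $\iota$. If $N\cdot x$ is immersed, then so is its pull-back $N\cdot\iota$, and
$j!$ divides $N$. The converse is Proposition \ref{upper}.
\end{proof}

Multiplying $M$ by spheres of dimension greater than $k$, we get such manifolds in all sufficiently
large dimensions. Because of the passage to the limit, the proof does not say how large the
dimension has to be.

The questions of \cite{CG} are now answered.

\begin{cor}
\label{answer}
Let $k\geq 1$.
\begin{enumerate}
\item The least $N>0$ such that $N\cdot z$ is immersed for every homology class $z$ of codimension $k$
in every manifold with torsion-free homology is $\lfloor (k-1)/2\rfloor!$.
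\item All such classes are immersed if and only if $k\leq 4$.
\item In each codimension $k\geq 5$ there is a Steenrod representable class of infinite order which
is not immersed.
\end{enumerate}
\end{cor}

\begin{proof}
The first statement combines Proposition \ref{upper} with Theorem \ref{main}, and the second follows
from it. For the third, take the dual of the class $x$ of Theorem \ref{main}. As $M$ has no torsion,
its Atiyah--Hirzebruch spectral sequence for $MU$ degenerates. So $x$ lifts to $MU^k(M)$, and its dual
is Steenrod representable.
\end{proof}

\begin{rem}
For embeddings there is no such multiple, already when $k=3$. This follows from the argument of
\cite{BHK}, run at an arbitrary odd prime $p$. The reduced mod $p$ cohomology of $MSO(3)$ lies in odd
degrees, so $y\cdot P^1y=0$ for every class $y$ dual to an oriented submanifold of codimension $3$.
For the generator $x\in H^3(SU(p+1))$ we have $x\cdot P^1x\neq 0$. So the dual of $N\cdot x$ can be
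embedded only if $p$ divides $N$.
\end{rem}

\begin{exa}
\label{low}
{\it Codimensions $5$ and $6$.}
The orientation $MU\to ku$ maps $Y$ to the $k$-th space of connective $K$-theory, inducing an
isomorphism on $H^k$. For $k=5$ this space is the $4$-connected cover of $SU$, and $H^5$ is generated
by $u_5/2$. For $k=6$ it is the $5$-connected cover of $BU$, and $H^6$ is generated by $c_3/2$.
The proof of Proposition \ref{upper} shows that $u_5$ and $c_3$ are immersed on all skeleta of these
spaces. The proof of Theorem \ref{main} shows that on sufficiently large skeleta their halves are not.
\end{exa}

A.~Cs\'epai \cite[5.5]{Cs} asked what can be said about representing integral classes by maps with
prescribed singularities. I expect that allowing singularities of bounded corank does not reduce the
multiple, though the argument above does not prove this.

\begin{conj}
\label{corank}
For any $k\geq 3$ and $c\geq 0$, the manifold of Theorem \ref{main} can be chosen so that the dual of
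$N\cdot x$ is represented by a smooth map $f$ with $\dim\op{Ker}df\leq c$ at all points only when
$\lfloor (k-1)/2\rfloor!$ divides $N$.
\end{conj}

Theorem \ref{main} is the case $c=0$.

\begin{thebibliography}{MSZ}

\bibitem[ABS]{ABS} M.~F.~Atiyah, R.~Bott, A.~Shapiro, {\it Clifford modules},
Topology {\bf 3} (1964), suppl.~1, 3--38.

\bibitem[AH]{AH} M.~F.~Atiyah, F.~Hirzebruch, {\it Vector bundles and homogeneous spaces},
Proc. Sympos. Pure Math. {\bf 3}, Amer. Math. Soc., 1961, 7--38.

\bibitem[BG]{BG} J.~C.~Becker, D.~H.~Gottlieb, {\it The transfer map and fiber bundles},
Topology {\bf 14} (1975), 1--12.

\bibitem[BHK]{BHK} C.~Bohr, B.~Hanke, D.~Kotschick, {\it Cycles, submanifolds, and structures on
normal bundles}, Manuscripta Math. {\bf 108} (2002), 483--494.

\bibitem[Bou]{Bou} N.~Bourbaki, {\it Commutative algebra, Chapters 1--7}, Springer, 1989.

\bibitem[Ca]{Ca} G.~Carlsson, {\it Equivariant stable homotopy and Segal's Burnside ring conjecture},
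Ann. of Math. {\bf 120} (1984), 189--224.

\bibitem[CG]{CG} D.~Crowley, M.~Grant, {\it Immersed but not embedded homology classes},
arXiv:2412.15359.

\bibitem[Cs]{Cs} A.~Cs\'epai, {\it Cobordisms of singular maps}, arXiv:2006.00852.

\bibitem[Fe]{Fe} M.~Feshbach, {\it The Segal conjecture for compact Lie groups},
Topology {\bf 26} (1987), 1--20.

\bibitem[GS]{GS} M.~Grant, A.~Sz\H{u}cs, {\it On realizing homology classes by maps of restricted
complexity}, Bull. Lond. Math. Soc. {\bf 45} (2013), 329--340.

\bibitem[Kap]{Kap} I.~Kaplansky, {\it The Weierstrass theorem in fields with valuations},
Proc. Amer. Math. Soc. {\bf 1} (1950), 356--357.

\bibitem[Kas]{Kas} T.~Kashiwabara, {\it Hopf rings and unstable operations},
J. Pure Appl. Algebra {\bf 94} (1994), 183--193.

\bibitem[MSZ]{MSZ} J.~P.~May, V.~P.~Snaith, P.~Zelewski, {\it A further generalization of the Segal
conjecture}, Quart. J. Math. Oxford {\bf 40} (1989), 457--473.

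\bibitem[Mi]{Mi} H.~Miller, {\it Stable splittings of Stiefel manifolds},
Topology {\bf 24} (1985), 411--419.

\bibitem[RW]{RW} D.~C.~Ravenel, W.~S.~Wilson, {\it The Hopf ring for complex cobordism},
J. Pure Appl. Algebra {\bf 9} (1977), 241--280.

\bibitem[Th]{Th} R.~Thom, {\it Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables},
Comment. Math. Helv. {\bf 28} (1954), 17--86.

\bibitem[Vi]{Vi} A.~Vishik, {\it Stable and unstable operations in algebraic cobordism},
Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 52} (2019), 561--630.

\bibitem[We]{We} R.~Wells, {\it Cobordism groups of immersions}, Topology {\bf 5} (1966), 281--294.

\bibitem[Wi]{Wi} W.~S.~Wilson, {\it The $\Omega$-spectrum for Brown--Peterson cohomology, Part I},
Comment. Math. Helv. {\bf 48} (1973), 45--55.

\end{thebibliography}

\end{document}
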